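# A Short Proof of the Stability of Free and Hyperbolic Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Sela's theorem that non-abelian free groups, and more generally non-elementary torsion-free hyperbolic groups, are stable. From quantifier elimination we use only a normal form for formulas, and none of the procedures that produce it. The main step describes the solutions of a system of equations whose coefficients lie in two independent submodels of a nonstandard free group.

&nbsp;

Sela [Se5] and Kharlampovich and Myasnikov [KM2] proved that over a free group every formula is equivalent to a Boolean combination of $\forall\exists$ formulas. Sela extended this to torsion-free hyperbolic groups [Se7]. Kharlampovich and Myasnikov [KM3] extracted from these proofs a sharper statement: it suffices to use formulas which say that every solution of one system of equations extends to a solution of another.

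Free groups are not superstable [Po], but Sela proved that they, and all non-elementary torsion-free hyperbolic groups, are stable [Se8]. His argument reruns the sieve procedure of quantifier elimination, with its proof of termination, to show that Diophantine sets are equational. Further runs construct duo limit groups, which are combined with the uniform bounds on rigid and strictly solid families of [Se3]. We know of no other proof (cf. section 7 in [Pi]). The proof in this paper (theorem 5.2) takes the normal form of [KM3] as given. Beyond that statement it uses neither the sieve procedure, nor the bounds of [Se3], nor any result of [Se8].

A failure of stability is witnessed by two terms of an indiscernible sequence that cannot be interchanged. These terms generate two submodels, $M_1$ and $M_2$, of a nonstandard free group. In section 1 we study the group that they generate, by a cancellation argument in a tree. In section 2 we show that every solution of a system over $\langle M_1,M_2\rangle$ is obtained from elements of this group by finitely many substitutions and twists. These two sections concern free groups only.

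In section 3 we pass to hyperbolic groups and deduce that Diophantine sets are equational. In section 4 we show that a universal quantifier over the substitutions and twists of section 2 can be replaced by a Diophantine condition. Stability follows in section 5.

We quote several standard results on actions on trees and on equations in hyperbolic groups, and state each where it is needed. Several ideas are borrowed as well. The scarcity of long non-periodic overlaps also underlies [Se3], and $\langle M_1,M_2\rangle$ plays the role of Sela's duo limit groups. Our resolutions are a weak form of those in [Se1]. Peripheral splittings come from [Bo], and the use of valuations from [MS]. Proposition 4.2 is a parametric form of the generalized Merzlyakov theorem of [Se2] and [KM1], and its proof follows the idea of a test sequence.

## §1. Two Independent Submodels

We regard $\mathbb N$ as a structure with a symbol for every finitary function, and code in it all the countable sets that we meet. Let $\mathcal N$ be an $\aleph_1$-saturated elementary extension. Every countable set $X$ has an extension $X^*$, first order statements transfer, and every substructure of $\mathcal N$ is elementary. We write $a=O(b)$ if $a\le nb$ for some standard $n$, and $a=o(b)$ if $na<b$ for all standard $n$. Two numbers have the same *scale* if each is $O$ of the other.

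Let $F$ be a finitely generated non-abelian free group. Then $F^*$ is the vertex set of a tree, with an $\mathbb N^*$-valued metric $d$, on which $F^*$ acts from the left. We write $\|g\|$ for translation length. A *line* $\ell$ is the axis of a non-trivial element. Its stabilizer has the form $C_\ell=\{c^n:n\in\mathbb Z^*\}$, and $\|c\|$ is its *period*. Distinct lines overlap in less than the sum of their periods. If $g\neq1$ moves $p$ by at most $r$, then $\|g\|\le r$ and the axis of $g$ passes within $r/2$ of $p$.

For infinite $\lambda$, a *$\lambda$-cone* consists of the points at distance $O(\lambda)$ from a given point, modulo distance $o(\lambda)$. With the standard part of $d/\lambda$ it is a real tree. Arcs are always non-degenerate. An *arc of a subset* $X\subset F^*$ is an arc in some cone, contained in the image of a segment whose endpoints lie in $X$ and in that cone. A line is *periodic* in a $\lambda$-cone if its period is $o(\lambda)$. Distinct periodic lines have no common arc.

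Throughout sections 1 and 2 we fix a non-constant indiscernible sequence $(e_i)_{i\in\mathbb Q}$ in $\mathcal N$. Let $\mathcal M_0$ be the substructure generated by the $e_i$ with $i\notin[0,1]$. Let $\mathcal M_1$ and $\mathcal M_2$ be generated over $\mathcal M_0$ by $e_0$ and by $e_1$, respectively. Let $M_0,M_1,M_2$ be the corresponding subgroups of $F^*$. They all contain $F$. Moving the index $1$ slightly to the right, or the index $0$ slightly to the left, gives:

$(*)$ *A formula over $\mathcal M_1$ that has a solution in $\mathcal M_2$ has a solution in $\mathcal M_0$. The same holds with $1$ and $2$ interchanged.*

In particular $M_1\cap M_2=M_0$. All the statements below are symmetric in $M_1$ and $M_2$.

**Lemma 1.1.** *Let $p\in M_1$.*

1. *There is $m_0\in M_0$ with $d(p,m_0)=O(d(p,m))$ for every $m\in M_2$.*
2. *There is $u\in M_1$, on a segment with endpoints in $M_0$, such that $u\in[p,m]$ for every $m\in M_0$.*

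*Proof:* Let $r(i,j)$, $i<j$, take values in an ordered set. Suppose that the largest of the three values on any triple is attained twice, and that comparisons between values depend only on the order of the indices. The pattern $r(i,k)<r(i,j)=r(j,k)$, for $i<j<k$, is impossible, since a fourth index $l>k$ gives $r(i,k)=r(k,l)=r(j,k)$. Hence either $r(i,j)=f(j)$ with $f$ non-decreasing, or $r(i,j)=f(i)$ with $f$ non-increasing.

Write $p$ as a function of $e_0$ over $\mathcal M_0$, and let $p_i$ be its value at $e_i$. The sequence $(p_i)$ is indiscernible on an open interval around $[0,1]$. Fix $a<0$ and $b>1$ in this interval, so that $p_a,p_b\in M_0$.

For (1), let $r(i,j)$ be the scale of $d(p_i,p_j)$. In the first case take $m_0=p_a$. Near $0$ the sequence is indiscernible over a given $m\in M_2$. If the scale of $d(p_0,m)$ were less than $f(0)$, then that of $d(p_i,m)$ would be less than $f(i)\le f(0)$ for $i<0$ close to $0$. This contradicts $r(i,0)=f(0)$. In the second case take $m_0=p_b$ and argue with $i>0$.

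For (2), take $a$ and $b$ so close to $[0,1]$ that the sequence is indiscernible over $m$ on an open interval containing them. Let $-r(i,j)$ be the Gromov product of $p_i$ and $p_j$ at $m$. In both cases the median $u$ of $p_a,p,p_b$ is the point of $[m,p]$ at distance $-f(0)$ from $m$. The case $m=1$ shows that $u$ does not depend on $a$ and $b$. $\square$

**Definition 1.2.** A *sheet* is a coset $gM_1$ or $gM_2$, with $g\in F^*$. The *lines* of a sheet $gM$ are the axes of the non-trivial elements of $gMg^{-1}$. Its *arcs* are its arcs as a subset, together with all arcs in its periodic lines. Two distinct sheets are *adjacent* if they meet or have a common line.

By elementarity, a sheet contains the projections of its points to its lines. It also contains the endpoints of the overlap, or of the bridge, between any two of its lines. So disjoint sheets have at most one common line. Distinct sheets that meet are cosets of different groups, and their intersection is a coset of $M_0$.

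The language contains the function $n\mapsto\lfloor rn\rfloor$ for every real $r\geq 0$. So if a segment in a cone has its endpoints in a sheet, or in a coset of $M_0$, then each of its points is represented by a point of that set.

Two lines of $M_\epsilon$ in the same $F^*$-orbit are in the same $M_\epsilon$-orbit. By $(*)$, an orbit that contains lines of both $M_1$ and $M_2$ contains a line of $M_0$. Choose a set $\mathcal C$ of lines of $M_1$ or $M_2$, one from each orbit that contains such a line, taking a line of $M_0$ whenever possible. The sheets that have $\ell\in\mathcal C$ as a line are then exactly the $tM_\epsilon$, where $t\in C_\ell$ and $\ell$ is a line of $M_\epsilon$. We set
$$C^0_\ell=(C_\ell\cap M_1)(C_\ell\cap M_2),\qquad H_0=\langle M_1,M_2\rangle,\qquad H=\langle H_0,\ C_\ell:\ell\in\mathcal C\rangle .$$
The sheets contained in $H$ form a connected component, $\mathcal G$, of the adjacency graph.

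**Lemma 1.3.** *For two sheets $tM$ and $t'M'$ with the line $\ell\in\mathcal C$, where $t,t'\in C_\ell$, the following are equivalent: (a) they meet; (b) they contain points of $\ell$ whose distance is $O$ of the period; (c) $t^{-1}t'\in C_\ell^0$.*

*Proof:* Projecting a common point to $\ell$ shows that (a) implies (b). Clearly (c) implies (a). Assume (b), and let $o$ be the projection of $1$ to $\ell$. The two points are within one period of $tuo$ and $t'u'o$, for some $u\in C_\ell\cap M$ and $u'\in C_\ell\cap M'$. So $tu$ and $t'u'$ differ by a standard power of the generator of $C_\ell$, which gives (c). $\square$

**Lemma 1.4.** *If an arc of a sheet lies in a periodic line, that line is a line of the sheet. If two sheets have a common arc that lies in no periodic line, they meet. In particular, distinct sheets with a common arc are adjacent.*

*Proof:* The first statement is clear for an arc in a periodic line of the sheet. Otherwise, translate the sheet to $M\in\{M_1,M_2\}$, let $p,q\in M$ represent the endpoints of the arc, and set $r=d(p,q)$. The given line is the only line of period less than $r/10$ that passes within $r/10$ of both $p$ and $q$. By elementarity it is a line of $M$.

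For the second statement let the other sheet be $gM'$, and let $gp',gq'$ represent the same endpoints, with $p',q'\in M'$. Since the arc lies in no periodic line, there is a standard rational $\eta>0$ such that every non-trivial element moves $p$ or $q$ by more than $10\eta r$.

The pair $(p',q')$ has a translate within $\eta r$ of $(p,q)$. Hence so does some pair $(p'',q'')$ in $M\cap M'$, by $(*)$ if $M\neq M'$. By elementarity the translating element $g_1$ can be taken in $M$. Now $g^{-1}g_1$ carries $(p'',q'')$ to within $2\eta\, d(p',q')$ of $(p',q')$, and therefore so does some $g_2\in M'$. The element $gg_2g_1^{-1}$ moves both $p$ and $q$ by less than $10\eta r$, so it is trivial. Thus $g_1=gg_2$ lies in both sheets. $\square$

A *face* of a sheet is one of its points, a coset of $M_0$ contained in it, or the set of its points on one of its lines.

**Lemma 1.5.** *Let $J,J'$ be faces of a sheet. If both are cosets, assume that they have no common arc. Then there is an almost closest pair, that is, $(p,q)\in J\times J'$ with $d(p,q)=O(d(p',q'))$ for all $(p',q')\in J\times J'$.*

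*Proof:* If neither face is a coset, use elementarity. For a point and a coset, use lemma 1.1(1).

For a coset and a line, project the coset to the line. If there are three distinct projections, the middle one is a median of points of the coset, so the faces meet. Otherwise, apply lemma 1.1(1) to the one or two projections.

Suppose that both faces are cosets and that there is no almost closest pair. Fix $x\in J'$. By lemma 1.1(2) there is a point $u$ of the sheet, on a segment with endpoints in $J$, that lies on $[x,p]$ for all $p\in J$.

Take any pair $(p_1,q_1)$, at distance $r$. Then $r$ is infinite, and there is a pair $(p_2,q_2)$ at distance $o(r)$. Both $d(p_1,p_2)$ and $d(q_1,q_2)$ are $O(r)$, since otherwise $[p_1,p_2]$ and $[q_1,q_2]$ give a common arc. One of them is at least $r/3$. Hence $\mathcal M_0$ contains an integer $\rho\le r/2$ of the scale of $r$.

Choose $m\in J$ with $u\in[p_2,m]$. The initial segments of length $\rho$ of $[p_2,m]$ and of $[q_2,x]$ would give a common arc of $J$ and $J'$ if $d(p_2,u)>r$. So $u$ is within $O(r)$ of both faces. This holds for every pair $(p_1,q_1)$. The points of $J$ and $J'$ that lemma 1.1(1) assigns to $u$ therefore form an almost closest pair, a contradiction. $\square$

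A *chain* is a sequence of distinct sheets $A_k$ in which consecutive sheets are adjacent. We use three kinds:

- finite chains $A_0,\dots,A_n$, with given endpoints in $A_0$ and $A_n$;
- cyclic chains with at least three terms;
- bi-infinite chains with $A_{k+n}=hA_k$, for some $h\in F^*$ and $n\ge1$.

A chain is *taut* if only consecutive sheets have common arcs, and no arc belongs to three sheets.

Each neighbour of $A_k$ determines a face of $A_k$: their intersection if they meet, and otherwise the points of $A_k$ on their common line. At the ends of a finite chain we use the given endpoints. In a taut chain, lemma 1.5 gives an almost closest pair $(p_k,q_k)$ for the incoming and outgoing faces of $A_k$. In the bi-infinite case we choose these pairs $h$-equivariantly. The *path* of the chain is the concatenation of the segments $s_k=[p_k,q_k]$ and $t_k=[q_{k-1},p_k]$.

**Proposition 1.6.** *Let $\lambda$ be the largest length of a segment in the path of a taut chain. If $\lambda$ is infinite, then in the $\lambda$-cone the path traverses some arc exactly once.*

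*Proof:* Call a segment long if it is non-degenerate in the cone. A long $s_k$ is an arc of $A_k$. A long $t_k$ is an arc of both $A_{k-1}$ and $A_k$; when these are disjoint, this follows from lemma 1.3. By tautness, two segments $t_k,t_l$ have no common arc. This proves the proposition if no $s_k$ is long.

Let $s_k$ be long. By tautness it can share an arc only with $s_{k-1},t_k,t_{k+1},s_{k+1}$. We claim that every point of an arc that it shares with $s_{k-1}$ or $t_k$ is represented by a point of the incoming face. If this face is a coset, the claim is clear for $t_k$, and follows from lemma 1.1(1) for $s_{k-1}$. Otherwise, the arc lies in the common line by lemma 1.4, and we project a representative in $A_k$ to that line. The same holds for $s_{k+1}$, $t_{k+1}$ and the outgoing face.

Consider the union of $p_k$ with the arcs shared on the incoming side, and the union of $q_k$ with those shared on the outgoing side. These are non-empty closed subsets of $s_k$. They are disjoint, because $(p_k,q_k)$ is almost closest. So they do not cover $s_k$. $\square$

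**Corollary 1.7.** *Every embedded cycle of length at least $4$ in $\mathcal G$ has a chord. Any three pairwise adjacent sheets have a common line.*

*Proof:* There is no taut cyclic chain. Indeed, a closed path in a tree cannot traverse an arc just once. If $\lambda$ is finite, then $p_0$ lies in all the sheets, as they are invariant under right multiplication by $F$, whereas a point lies in only two sheets.

A chordless cycle of length at least $4$ would be taut, by lemma 1.4. A triangle is not taut, so its three sheets have a common arc. Two of them are cosets of the same group, hence disjoint. By lemma 1.4 the arc lies in a periodic line, which is a line of all three. $\square$

**Theorem 1.8.**

1. *Distinct left cosets of $H$ have no common arc.*
2. *Every non-trivial $h\in H$ moves some point of $H$ by $O(\|h\|)$.*
3. *Let $\mu\ge1$. If two non-commuting elements of $H$ move a point $o\in F^*$ by $O(\mu)$, then $H$ has a point within $O(\mu)$ of $o$.*

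*Proof:* (1) Join $h,h'\in H$ by a shortest finite chain, which is taut. By proposition 1.6, the segments of its path are finite or of length $O(d(h,h'))$. So in a cone that contains $h$ and $h'$, the segment $[h,h']$ is covered by finitely many arcs of sheets in $\mathcal G$. If $H$ and $gH$ have a common arc, then so do a sheet in $H$ and a sheet in $gH$. These are equal or adjacent, so $g\in H$.

(2) Choose $A\in\mathcal G$ that minimizes the distance $n$ from $A$ to $hA$. If the axis of $h$ is a line of $A$ we are done, and this covers $n=0$. Otherwise, concatenate the $h$-translates of a geodesic from $A$ to $hA$.

The sheets $A_{k-1}$ and $A_{k+1}$ are neither equal nor adjacent. For $n\ge2$ this follows from minimality. For $n=1$, equality would make the axis of $h^2$ a line of $A$. Adjacency would, by corollary 1.7, make the unique common line of $A$ and $hA$ invariant under $h$. By corollary 1.7 again, the sequence has no repetitions or chords at all, so it is a taut chain.

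Its point $p_0$ is moved by $O(\lambda)$, which suffices if $\lambda$ is finite. Otherwise, the arc of proposition 1.6 and its $h$-translates are each traversed once. So the distance from $p_0$ to $h^jp_0$ in the cone grows linearly in $j$, and $\lambda=O(\|h\|)$.

(3) Let $h,h'$ be the two elements, and let $p,p'$ be the points given by (2). We may assume that $d(o,p)\ge d(o,p')$ and $\mu=o(d(o,p'))$. The two axes pass within $O(\mu)$ of $o$ and overlap in length $O(\mu)$, so $[p,p']$ passes within $O(\mu)$ of $o$. Hence, in the $d(o,p)$-cone, $[p,o]$ is an arc of $H$ on the axis of $h$. Choose $n\in\mathbb Z^*$ with $d(h^{2n}p,o)=O(\mu)$. Then $h^n$ carries one half of this arc onto the other. By (1), $h^n\in H$, and $h^{2n}p$ is the required point. $\square$

**Proposition 1.9.** *$H$ is obtained from the free product of $M_1*_{M_0}M_2$ with the groups $C_\ell$, $\ell\in\mathcal C$, by identifying the two copies of each $C_\ell\cap M_\epsilon$. Each quotient $C_\ell/C^0_\ell$ is torsion-free.*

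*Proof:* Let $\tilde H$ be the group so presented. Define a connected graph $\tilde{\mathcal G}$ on the cosets of $M_1$ and $M_2$ in $\tilde H$. Its edges are the translates of $\{M_1,M_2\}$, and of the pairs of distinct cosets $\{tM,t'M'\}$, where $\ell\in\mathcal C$ is a line of $M$ and $M'$, and $t,t'\in C_\ell$.

The natural map $\tilde{\mathcal G}\to\mathcal G$ is surjective on the neighbours of $M_1$. It is also injective on them. The neighbours $mM_2$, $m\in M_1$, are distinguished by their intersections with $M_1$. The others have the form $mtM$ with $t\in C_\ell\setminus C_\ell^0$. By lemma 1.3, the image of such a neighbour is disjoint from $M_1$. Their unique common line determines $\ell$, and $m$ modulo $C_\ell\cap M_1$. Once $m$ is fixed, the image determines $t$ modulo $C_\ell\cap M$.

So the map is a covering. By corollary 1.7, triangles lift to triangles, and every closed path in $\mathcal G$ contracts through triangles. Hence the covering is an isomorphism. The kernel of $\tilde H\to H$ therefore lies in $M_1$, and is trivial.

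Finally, $\mathbb Z^*/\mathbb Z$ is a $\mathbb Q$-vector space, in which the integers of each $\mathcal M_\epsilon$ form a subspace. So $C_\ell/C_\ell^0$ is a $\mathbb Q$-vector space. $\square$

## §2. Resolutions

In section 1 we saw that distinct cosets of $H$ do not overlap at any scale. In this section we use this to describe the solutions of equations over $H_0$.

A finitely generated subgroup $L<F^*$ is a limit group, hence finitely presented [Se1]. So a homomorphism $L\to F^*$, such as the inclusion $\iota_L$, is an element of $Hom(L,F)^*$. It can be composed with elements of $Hom(L',L)^*$.

**Definition 2.1.** Let $L,L'<F^*$ be finitely generated groups that contain a finitely generated group $P\ge F$. We consider three kinds of families of homomorphisms $L\to L'$, all of whose members are the identity on $P$.

1. A *power family* is indexed by all $n\in\mathbb Z^k$. It sends the generators of $L$ to fixed words in $c_1^{n_1},\dots,c_k^{n_k}$ with coefficients in $L'$, for fixed $c_j\in L'$. A single homomorphism is a power family.
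2. A *free family* has $L'=L=L_1*\langle t\rangle$ with $P\le L_1$. Its members fix $L_1$ and send $t$ to an arbitrary element of $F$.
3. A *surface family* has $L'=L=\pi_1(K\cup\Sigma)$. Here a compact connected surface $\Sigma$ is attached along its non-empty boundary to a finite complex $K$, possibly disconnected, that contains the base point and carries $P$. Its members are induced by the homeomorphisms of $\Sigma$ that fix the boundary pointwise.

A *resolution over $P$* is the set of compositions $\psi_r\circ\dots\circ\psi_1$, where each $\psi_j$ runs over a fixed family of one of these kinds.

**Theorem 2.2.** *Let $F\le P_0\le L<F^*$ be finitely generated, with $P_0\le H_0$. There are a finitely generated group $L'$ with $P_0\le L'\le H_0$, a resolution $\Psi$ from $L$ to $L'$ over $P_0$, and $\psi\in\Psi^*$, such that $\iota_L=\iota_{L'}\circ\psi$.*

We first state the results that the proof quotes. A group $Q$ is *freely indecomposable relative to* a family $\mathcal E$ of subgroups if it fixes a vertex whenever it acts on a simplicial tree with trivial edge stabilizers and with $\mathcal E$ elliptic. Let $Aut(Q;\mathcal E)$ be the group of automorphisms that restrict to a conjugation on each member of $\mathcal E$.

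For a group $E$ with a fixed finite generating set, acting on a Cayley graph, let $|E|$ be the minimum over all vertices of the largest displacement by a generator. For $E<F^*$, the scale of $|E|$ is the largest scale of a translation length in $E$.

A *transverse covering* of a real tree is an invariant family of subtrees, called pieces, such that two pieces meet in at most one point and every arc is covered by finitely many pieces. The incidence graph of points and pieces is then a simplicial tree. A piece is *indecomposable* if, for any two arcs $I,J$ in it, $J$ is covered by a finite sequence of translates of $I$ in which consecutive translates share an arc.

**Theorem 2.3.** *Let $Q$ be finitely generated. In (1) and (2), let $Q$ be freely indecomposable relative to a finite family $\mathcal E$ of finitely generated subgroups.*

1. *Let $\Gamma$ be torsion-free hyperbolic. There are a finite set $\Phi\subset Q\setminus\{1\}$ and a constant $C$ with the following property. For every $\rho:Q\to\Gamma$ there is $\varphi\in Aut(Q;\mathcal E)$ such that $\rho\varphi$ kills an element of $\Phi$, or $|\rho\varphi(Q)|\le C(1+\max_{E\in\mathcal E}|\rho(E)|)$.*
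2. *A limit group $Q$ has an abelian JSJ splitting relative to $\mathcal E$. Up to finite index and inner automorphisms, every element of $Aut(Q;\mathcal E)$ is a product of: powers of finitely many fixed Dehn twists of this splitting; a mapping class, fixing the boundary, of each surface vertex; and an automorphism of each abelian vertex group, fixing the edge groups and the conjugates of members of $\mathcal E$ in it.*
3. *Let $Q$ be finitely presented and act minimally and non-trivially on a real tree $T$. Let finitely many points $o_j\in T$ and finite sets $B_j\subset Q$ be given. There are a real $Q$-tree $T'$, an equivariant piecewise isometric map $T'\to T$, and lifts $o_j'$ of the $o_j$, such that $[o'_j,go'_j]$ maps isometrically for all $g\in B_j$. Moreover, $T'$ has a transverse covering by indecomposable pieces and arcs without interior branch points.*
4. *Let $Q$ be finitely presented and act without inversions on a simplicial tree $\mathcal T$, and let a finitely generated subgroup $P$ fix a vertex $w$. There is a $Q$-tree with finite quotient and finitely generated stabilizers that maps equivariantly to $\mathcal T$, edges to edges, and in which $P$ fixes a preimage of $w$.*

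Part (1) is the shortening argument ([RS1], [Se1], [Se7], [WR]) in its relative form, for which see section 4 in [Pe] and theorem 5.1 in [Gu]. Part (2) is in section 4 of [GL1]. Part (3) is the geometric approximation of [LP], with the decomposition given in section 1 of [Gu]. Part (4) is Dunwoody's resolution; see section 2 in [GL2].

**Lemma 2.4.** *Algebraic subsets of $(F^*)^n$, with coefficients in $F^*$, satisfy the descending chain condition. The translation lengths in a finitely generated subgroup of $F^*$ have finitely many scales.*

*Proof:* Embed $F$ in $SL_2(\mathbb Q)$ so that it acts freely on the tree of a $p$-adic valuation $v$. Then $F^*<SL_2(\mathbb Q^*)$, and the first statement follows from Hilbert's basis theorem. For $g\ne1$, the length $\|g\|$ has the scale of $-v(tr\,g)$. The traces of a finitely generated subgroup lie in a finitely generated field, whose value group has finite rational rank by Abhyankar's inequality. Values of distinct scales are linearly independent. $\square$

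The *locus* of a tuple is the smallest algebraic set with coefficients in $H$ that contains it. Let $P$ be finitely generated with $F\le P\le H$, and let $L=\langle P,x\rangle$ for a finite tuple $x$. We call $z:L\to F^*$ *reachable* if $\iota_L=z\circ\psi$, where $\psi\in\Psi^*$ for a resolution $\Psi$ from $L$ to itself over $P$. Such a map is the identity on $P$.

**Lemma 2.5.** *Suppose that $L$ splits as a finite graph of finitely generated groups, with $P$ in one vertex group. Let $Q$ be another vertex group, freely indecomposable relative to its edge groups $E$. Then some reachable $z$ is not injective, or satisfies $|z(Q)|=O(1+\max|E|)$.*

*Proof:* Transfer theorem 2.3(1) and apply it to $\iota_Q$. Inner and standard automorphisms do not affect the conclusion, so we may take $\varphi$ to be a product as in theorem 2.3(2). Refine the splitting of $L$ by the JSJ splitting of $Q$. Each factor of $\varphi$ then extends to an automorphism of $L$ that fixes $P$.

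The inverse of each extension lies in a family of definition 2.1. The powers of a Dehn twist form a power family. So do the endomorphisms of an abelian vertex group that fix its edge groups. Mapping classes form a surface family; for a closed surface we put a disk into $K$. Let $z$ be $\iota_L$ composed with the extensions. $\square$

**Proposition 2.6.** *Suppose that the locus of $x$ is defined over $P$, and that $L\not\le H$. Then for some reachable $z$, the locus of $z(x)$ is strictly smaller.*

*Proof:* For reachable $z$, the tuple $z(x)$ lies in the locus of $x$. Suppose that the proposition fails, so that $z(x)$ and $x$ always satisfy the same equations over $H$. Put $\hat P=L\cap H$. Then every reachable $z$ is injective, is the identity on $\hat P$, and has $z^{-1}(H)=\hat P$. We will show that $L=\hat P$.

*Step 1: $L$ is freely indecomposable relative to $P$.* Otherwise $L=L_1*Q$, with $P\le L_1$ and $Q$ either infinite cyclic, or non-trivial and freely indecomposable. In the first case, the free family shows that the map that fixes $L_1$ and kills $Q$ is reachable. In the second, lemma 2.5 gives an injective $z$ with $|z(Q)|$ finite. Then $Q$ embeds in $F$ and is free. Both cases are impossible.

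*Step 2: peripheral trees.* A *peripheral tree* is a bipartite simplicial $L$-tree, with black and white vertices, that has finite quotient and non-trivial finitely generated stabilizers. We require the black vertices to form a single orbit $Lw$, with $P\le L_w\le\hat P$. One example is the star with a white center and the leaves $L/P$. By lemma 2.4 we can choose a peripheral tree that minimizes the largest scale of $|E|$, over the edge groups $E$. Let $\lambda$ represent this scale.

We *label* the black vertex $\gamma w$ by $\gamma\hat P$. A reachable $z$ assigns to it the coset $z(\gamma)H$, and two black vertices get the same coset exactly when they have the same label. Edge groups are conjugate into $\hat P$, so $|z(E)|=|E|$.

*Step 3: a white vertex.* Let $v$ be a white vertex with stabilizer $Q$, and let $\mu$ represent the largest scale of its edge groups. We claim that, for some reachable $z$ and some point $o$, every element of $z(Q)$ moves $o$ by $O(\mu)$, and the coset of every neighbour of $v$ has a point within $O(\mu)$ of $o$.

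By step 1, $Q$ is freely indecomposable relative to its edge groups. So lemma 2.5 gives $z$ and $o$ with the first property. We may assume that the $Q$-orbits of edges at $v$ are represented by $(v,\gamma_jw)$, with stabilizers $E_j$, where $\gamma_1=1$ and the other $\gamma_j$ are stable letters.

If $E_j$ is non-abelian, then $z(\gamma_j)H$ has a point within $O(\mu)$ of $o$ by theorem 1.8(3), and we set $c_j=1$. If $E_j$ is abelian, choose $1\ne c_j\in E_j$. By theorem 1.8(2), $z(\gamma_j)H$ has a point within $O(\mu)$ of the axis of $z(c_j)$. So $z(c_j)^{n_j}z(\gamma_j)H$ has a point within $O(\mu)$ of $o$, for some $n_j\in\mathbb Z^*$. Precompose $z$ with
$$q\mapsto c_1^{-n_1}q\,c_1^{n_1}\quad(q\in Q),\qquad \gamma_j\mapsto c_1^{-n_1}c_j^{n_j}\gamma_j ,$$
extended by the identity on the other vertex groups and stable letters. This is a product of powers of Dehn twists, so the new map is reachable. It satisfies the claim at the point $z(c_1)^{-n_1}o$.

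*Step 4: $\lambda$ is finite.* Suppose not. For each orbit of white vertices whose $\mu$ has the scale of $\lambda$, we modify the tree as follows.

Take $z$ and $o$ from step 3. Then $Q$ acts non-trivially, through $z$, on the $\lambda$-cone at $o$. Let $T$ be its minimal subtree. If $E_j$ is elliptic, choose a fixed point $o_j\in T$. Otherwise choose $o_j$ in the minimal subtree of $E_j$. Every arc of that subtree is an arc of $z(\gamma_j)H$, since this coset is $z(E_j)$-invariant and meets the cone.

Apply theorem 2.3(3), with $B_j$ a generating set of $E_j$. With the edge $e=(v,\gamma_jw)$ associate the subtree $Y_e\subset T'$ spanned by $E_jo'_j$, and extend equivariantly to all edges at $v$. Then $Y_e$ is a point in the elliptic case. Otherwise it maps into the minimal subtree of the stabilizer of $e$.

An arc piece has at most two points of each orbit in its interior. Subdivide the arc pieces at the orbits of the $o'_j$. An arc piece that shares an arc with $Y_e$ is now contained in $Y_e$.

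If a piece shares an arc with $Y_e$, give it the label of the black end of $e$. This label is unique. For an arc piece this is theorem 1.8(1). In an indecomposable piece, take arcs $I\subset Y_e$ and $I'\subset Y_{e'}$, and cover an arc that overlaps both by a sequence of overlapping translates of $I$. Each translate lies in some $Y_{\gamma e}$. By theorem 1.8(1), the label is constant along the sequence and equals the labels of both $e$ and $e'$.

Merge each maximal connected union of pieces with the same label into one piece, and replace $v$ by the incidence tree of the resulting transverse covering. If $Y_e$ is a point, attach $e$ to that point. Otherwise attach $e$ to the piece that contains $Y_e$, and collapse $e$. Finally, collapse all the edges at unlabelled pieces.

The resulting $L$-tree is bipartite, the vertices that come from points being white. Each new black vertex contains old black vertices, all with the same label. So there is one black orbit, and the stabilizer of the image of $w$ lies between $P$ and $\hat P$. The stabilizer of every edge at a new white vertex fixes a point of the corresponding cone. Hence all translation lengths in all edge groups are $o(\lambda)$.

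Apply theorem 2.3(4) to this tree. Finitely many Stallings folds of the resulting map bring the black vertices back into a single orbit, and folds keep the stabilizers finitely generated. Then delete the edges with trivial stabilizer. By step 1, the component fixed by $P$ is $L$-invariant. It is a peripheral tree of smaller scale, a contradiction.

*Step 5.* Since $\lambda$ is finite and $F\le H$, step 3 shows that all the neighbours of a white vertex get the same coset, $oH$. They therefore have the same label. The tree is connected, so all the labels coincide, and $L=\hat P$. $\square$

*Proof of theorem 2.2:* Suppose first that $L\le H$. Write the generators of $L$ in the generators of proposition 1.9. The relations of $L$, and equalities that express the generators of $P_0$ in terms of $M_1\cup M_2$, follow from finitely many relations of that presentation. Since $C_\ell/C^0_\ell$ is torsion-free, the elements of $C_\ell$ that are involved lie in a subgroup $C_\ell^0\oplus\langle t_1\rangle\oplus\dots\oplus\langle t_k\rangle$.

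Let $c$ generate $C_\ell$. Replacing each $t_j$ by an arbitrary power $c^{n_j}$, for each $\ell$ that occurs, preserves all these relations. This defines a power family over $P_0$, from $L$ to a finitely generated subgroup of $H_0$. The actual exponents $n_j\in\mathbb Z^*$ of the $t_j$ give back $\iota_L$.

In general, we prove the theorem for all the groups $\langle P,x\rangle$, with $P_0\le P\le H$ finitely generated, by Noetherian induction on the locus of $x$. An inclusion is a power family, so we may enlarge $P$ until the locus is defined over it. If $L\not\le H$, take $z$ from proposition 2.6. The induction hypothesis applies to $z(L)=\langle P,z(x)\rangle$. Compose the resolution that reaches $z$, the map $L\to z(L)$, and the resolution of $z(L)$. $\square$

## §3. Diophantine Sets

Theorem 2.2 shows in particular that a system over $H_0$ that is solvable in $F^*$ is solvable in $H_0$. In this section we deduce that Diophantine sets are equational.

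From now on $\Gamma$ is a non-elementary torsion-free hyperbolic group, and $\pi:F\to\Gamma$ is an epimorphism. A set is *Diophantine* if it is defined by a positive existential formula with coefficients in $\Gamma$. We pass from $\Gamma$ to $F$ by the canonical representatives of Rips and Sela.

**Theorem 3.1** ([RS2], section 4). *For a finite system $U(x)=1$ over $\Gamma$ there are finitely many pairs $(\theta,\tilde U)$, where $\theta:\Gamma\to F$ is a set-theoretic section of $\pi$ and $\tilde U(x,y)=1$ is a finite system over $F$, such that:*

1. *every solution in $\Gamma$ of $\tilde U$, with its coefficients read through $\pi$, restricts to a solution of $U$;*
2. *if $U(g)=1$ in $\Gamma$, then for one of the pairs, $\tilde U(\theta(g),y)=1$ is solvable in $F$.*

The section is applied to each coordinate separately. So the lift of a parameter in $\mathcal M_\epsilon$ lies in $M_\epsilon$.

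Following [PS], a set $D(p,q)$ is *equational* if there is a bound on the length of sequences $(a_i,b_i)$ for which $D(a_i,b_j)$ holds when $i<j$ and fails when $i=j$.

**Theorem 3.2** (cf. theorem 2.1 in [Se8]). *Diophantine sets over $\Gamma$ are equational.*

*Proof:* Otherwise, by Ramsey's theorem and compactness, some $\mathcal N$ contains an indiscernible sequence $e_i=(a_i,b_i)$ with this pattern. Choose a disjunct of $D$ that holds at $(a_0,b_1)$. Lift a witness by theorem 3.1, and write $\tilde a_i=\theta(a_i)$ and $\tilde b_i=\theta(b_i)$.

Apply theorem 2.2 to $P_0=\langle F,\tilde a_0,\tilde b_1\rangle$ and the group $L$ generated over it by the solution of $\tilde U$. Any standard member of $\Psi$ gives a solution in $H_0$. Write it as a tuple of words $w(u_0,v_1)$, where $u_i$ and $v_i$ are functions of $e_i$ over $\mathcal M_0$. By indiscernibility,
$$\tilde U(\tilde a_i,\tilde b_j,w(u_i,v_j))=1$$
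for all $i<j$ in $[0,1]$.

For fixed $j$, this system defines an algebraic set $Z_j$ of tuples $(\tilde a,u)$. If the equality failed for $i=j$, the sets $\bigcap_{j>i}Z_j$ would strictly decrease as $i$ decreases, contrary to lemma 2.4. So it holds for $i=j$. Applying $\pi$ gives $D(a_i,b_i)$, a contradiction. $\square$

**Corollary 3.3.** *Let $D$ be Diophantine.*

1. *If $(u_i,v_i)_{i\in[0,1]\cap\mathbb Q}$ is indiscernible, then $D(u_0,v_1)$ holds if and only if $D(u_1,v_0)$ does.*
2. *For any $X\subset\Gamma^k$, the set $\{z: D(g,z)\text{ for all }g\in X\}$ is Diophantine.*
3. *The set $\{(c,z): D(c^n,z)\text{ for all }n\in\mathbb Z\}$ is Diophantine.*

*Proof:* (1) Suppose that only $D(u_0,v_1)$ holds. For indices $i_1<j_1<i_2<j_2<\cdots$, the pairs $(u_{j_k},v_{i_k})$ contradict equationality. For the converse, reverse the order.

(2) By equationality, the intersection equals a finite subintersection.

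(3) Suppose that $D(c^n,z)$ holds for $0\le n<r$ and fails for $n=r$. For $1\le i,j\le r$, the formula $D(c^i\cdot c^{r-j},z)$ holds when $i<j$ and fails when $i=j$. Equationality of $D(uv,z)$, with the variables divided into $u$ and $(v,z)$, bounds $r$ independently of $c$ and $z$. The same applies to $c^{-1}$. So finitely many exponents suffice. $\square$

## §4. Universal Quantifiers along a Resolution

Corollary 3.3 removes universal quantifiers over free variables and over exponents. In this section we treat surfaces as well, and obtain the following.

**Theorem 4.1.** *Let $\Psi$ be a resolution from $L$ to $L'$ over $P_0$, and let $D\subset Hom(L,\Gamma)$ be Diophantine. There is a Diophantine set $D'\subset Hom(L',\Gamma)$ such that, for every $\rho:L'\to\Gamma$:*

1. *if all homomorphisms $L\to\Gamma$ that agree with $\rho$ on $P_0$ lie in $D$, then $\rho\in D'$;*
2. *if $\rho\in D'$, then $\rho\psi\in D$ for all $\psi\in\Psi$.*

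Let $\Sigma$ be a compact connected surface with $b\ge1$ boundary components, and mark a point on each. Let $\Pi$ be the fundamental groupoid on the marked points, and $S$ the fundamental group at the first. A homomorphism $s:\Pi\to\Gamma$ is a finite tuple, and we write $c_1,\dots,c_b$ for its values on the boundary loops. Let $W(s)$ be the set of homomorphisms with the same boundary values. Mapping classes $\varphi$ that fix the boundary act on $W(s)$.

**Proposition 4.2.** *For every Diophantine $D(s,z)$ there is a Diophantine $D'(s,z)$ such that*
$$\forall t\in W(s)\ D(t,z)\quad\Longrightarrow\quad D'(s,z)\quad\Longrightarrow\quad\forall\varphi\ D(s\varphi,z).$$

Call $\Sigma$ *large* if it is a one-holed torus or $\chi(\Sigma)\le-2$. These are the surfaces with boundary that carry arational measured laminations, and they carry pseudo-Anosov maps. Cones of $\Gamma^*$ are defined as in section 1, using a word metric, and are real trees. We quote three results.

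**Theorem 4.3.**

1. ([GLS], appendix.) *Suppose that $\Sigma$ is large, $s(S)$ is non-abelian, and all $c_l\ne1$. Then for every finite subset of $S$, some element of $W(s)$ is injective on it.*
2. ([Se7], section 1; [WR].) *$\Gamma$ is equationally Noetherian. There is no infinite sequence of proper epimorphisms between finitely generated subgroups of $\Gamma^*$.*
3. ([Gu], theorem 5.1, with [Se7], section 1.) *Let a finitely generated subgroup of $\Gamma^*$ act non-trivially on a cone, and be freely indecomposable relative to an elliptic subgroup. Then its minimal subtree has a transverse covering by arcs, lines with abelian stabilizers, and surface pieces. The stabilizer of a surface piece is the fundamental group of a compact surface, acting dually to an arational measured lamination.*

**Lemma 4.4.** *On a large surface there is a measured lamination $\nu$ with the following properties. It is a projective limit of two-sided non-peripheral simple closed geodesics. It has $i(\nu,\gamma)>0$ for every non-trivial non-peripheral $\gamma\in S$. It is not lifted through any covering $\Sigma\to\Sigma'$ of degree greater than one with $\Sigma'$ large.*

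*Proof:* If $\chi(\Sigma)\le-2$, let $\alpha$ be a separating curve that cuts off a subsurface $\Sigma_0$ with $\chi(\Sigma_0)=-1$. On a one-holed torus, which has no such coverings, let $\alpha$ be non-separating. Let $\mathcal O$ be the orbit of $\alpha$ under mapping classes. Its closure $\overline{\mathcal O}$ in the space of projective measured laminations is compact.

No curve in $\mathcal O$ is a lift. Suppose that $\alpha$ is the full preimage of a curve $\alpha'$. Then $\Sigma_0$ covers a component of $\Sigma'\setminus\alpha'$, with degree one since $\chi(\Sigma_0)=-1$. If $\alpha'$ is two-sided, it follows that $\alpha\to\alpha'$ has degree one, and hence so has the covering. If $\alpha'$ is one-sided, its complement is connected. Then $\Sigma'$ is non-orientable with $\chi(\Sigma')=-1$, so it is not large. Thus, for each of the countably many coverings, the lifts form a closed nowhere dense subset of $\overline{\mathcal O}$.

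For each $\gamma$, the closed set $\{i(\cdot,\gamma)=0\}$ is also nowhere dense in $\overline{\mathcal O}$. Indeed, let $\alpha_1\in\mathcal O$ lie in it. Iterating a pseudo-Anosov map gives $\beta\in\mathcal O$ that crosses both $\alpha_1$ and $\gamma$. The images of $\beta$ under powers of the twist along $\alpha_1$ converge to $\alpha_1$, and all of them cross $\gamma$. Baire's theorem gives $\nu$. $\square$

*Proof of proposition 4.2:* Call a Diophantine set *safe* if it implies the right-hand condition. It suffices to cover the set defined by the left-hand condition by finitely many safe sets. We use induction on $b$. Corollary 3.3 deals with the degenerate cases.

*Some $c_l$ is trivial.* If $b=1$, then $W(s)$ does not depend on $s$, and corollary 3.3(2) applies. If $b>1$, a homomorphism with $c_l=1$ consists of a homomorphism on the surface with that component capped, together with an arbitrary value on one arc. Quantify universally over this value and apply the induction hypothesis. In both cases we add the equation $c_l=1$.

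*The group $s(S)$ is abelian.* Take free generators $\gamma$ of $\Pi$ that start at the first marked point. Consider the maps $\gamma\mapsto\xi(\gamma)s(\gamma)$, where $\xi:\Pi\to s(S)$ is a homomorphism that vanishes on the boundary loops. They lie in $W(s)$ and include all the $s\varphi$. They are given by fixed words in $s$ and in arbitrary powers of the generators of $s(S)$. Quantify over the exponents by corollary 3.3(3), and add the equations which say that $s(S)$ is abelian.

*The group $S$ is non-abelian and $\Sigma$ is not large.* Then commuting Dehn twists generate a subgroup of finite index in the mapping class group. So the right-hand condition is itself Diophantine, by corollary 3.3(3).

The pairs $(s,z)$ that remain satisfy the left-hand condition and the hypotheses of theorem 4.3(1). They form a definable set. There are countably many safe sets, so by saturation it suffices to put each such pair in $\Gamma^*$ into a safe set. We include the generators of $\Gamma$ in $z$, and write $c$ for the tuple of boundary values.

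*Step 1: a generic point of $W(s)$.* Let $\alpha$ be a two-sided simple closed geodesic, with Dehn twist $\tau$. If the geodesic representative of $\gamma\in\Pi$ crosses $\alpha$ exactly $k$ times, then for $s_0:\Pi\to\Gamma$ we have
$$s_0\tau^n(\gamma)=u_0\,a^{\pm n}u_1\cdots a^{\pm n}u_k,\qquad a=s_0(\alpha).$$
If $s_0$ is injective on a large enough finite subset of $S$, then $a\ne1$ and none of $u_1,\dots,u_{k-1}$ commutes with $a$. The length of the product is then $nk$ times the stable length of $a$, up to an error bounded independently of $n$.

Apply this, with theorem 4.3(1) and transfer, to curves that converge to the lamination $\nu$ of lemma 4.4. By saturation we obtain $t\in W(s)$ and an infinite $\lambda$ such that:

- the entries of $z$ and $c$ have length $o(\lambda)$, and those of $t$ have length $O(\lambda)$;
- for $\gamma\in S$, the translation length of $t(\gamma)$ on the $\lambda$-cone at $1$ is $i(\nu,\gamma)$.

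In particular $t$ is injective on $S$, and we identify $S$ with its image. Let $g_1=1,g_2,\dots,g_b$ be the values of $t$ on arcs from the first marked point to the others. The boundary elements of $S$ are then $g_lc_lg_l^{-1}$. Set $A=\langle z,c\rangle$ and $G=\langle A,t\rangle$.

*Step 2: a short witness.* Some disjunct $\exists y\,V(y,t,z)=1$ of $D$ holds. By theorem 4.3(2), choose $y$ so that every homomorphism from $R=\langle G,y\rangle$ to $\Gamma^*$ that fixes $G$ is injective. Then $R$ is freely indecomposable relative to $G$. By theorem 2.3(1), we may change $y$ so that the generators of $R$ move some point by $O(\lambda)$. Two non-commuting elements of $G$ move both this point and $1$ by $O(\lambda)$. By acylindricity of the action of $\Gamma$ on its Cayley graph, the two points are at distance $O(\lambda)$. So $R$ acts on the cone at $1$, with $A$ elliptic.

*Step 3: the structure of $R$.* Recall that if $S$ acts on a simplicial tree with elliptic boundary elements and no fixed vertex, then some essential non-peripheral simple closed curve fixes an edge [MS].

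Consider an action of $R$ with trivial edge stabilizers in which $A$ fixes a vertex. Then $S$ is elliptic, and it fixes the same vertex because it contains $c_1\neq 1$. So does each $g_l$, because $g_lc_lg_l^{-1}\in S$. Hence $R$ is freely indecomposable relative to $A$, and theorem 4.3(3) applies.

In the incidence tree of the transverse covering, the boundary elements of $S$ are elliptic, and no non-trivial non-peripheral element fixes an edge. So $S$ fixes a vertex. As $S$ is non-abelian and has no fixed point in the cone, this vertex is a surface piece $Y$, with stabilizer $S'$. The boundary elements of $S$ are elliptic, hence peripheral in $S'$. An embedding of surface groups with this property is induced by a finite covering. The lamination $\nu$ is lifted through this covering, so $S'=S$.

Collapse the edges of the incidence tree that are not incident to a translate of $Y$. Let $v$ be the image of a point fixed by $A$. The element $g_lc_lg_l^{-1}$ fixes the path from $Y$ to $g_lv$. A non-trivial element fixes at most one point of a surface piece, so this path is a single edge. The only non-trivial point stabilizers of $S$ in $Y$ are the boundary subgroups. So these $b$ edges represent all the orbits of edges with non-trivial stabilizer.

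Delete the other edges. Since $R$ is freely indecomposable relative to $A$, it preserves the component of $v$. By Bass–Serre theory, $R$ is presented by $R_v$, $S$ and $g_2,\dots,g_b$, subject only to the relations that identify the boundary elements of $S$ with the $g_lc_lg_l^{-1}$.

*Step 4: a safe set.* Write $y=w(t,u)$, with $u$ a finite tuple in $R_v$. After enlarging $u$, the equalities $V(w(t,u),t,z)=1$ follow from the boundary relations and finitely many relations $\Theta(u,z,c)=1$ of $R_v$. Whenever $\Theta(u',z',c')=1$ in $\Gamma$, and $t'$ has the boundary values $c'$, the tuple $w(t',u')$ therefore witnesses $D(t',z')$. So $\exists u\,\Theta(u,z,c)=1$ defines a safe set that contains the given pair. $\square$

*Proof of theorem 4.1:* The statement is preserved under composition, so we may assume that $\Psi$ is a single family. For a power family, take $D'=\{\rho:\rho\psi\in D\text{ for all }\psi\in\Psi\}$ and use corollary 3.3(3). For a free family, quantify over all images of $t$ in $\Gamma$ and use corollary 3.3(2).

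For a surface family, choose paths from the base point to the vertices of $K$. These extend $\rho$ to the fundamental groupoid of $K\cup\Sigma$. The extension is a pair $(s,z)$ of tuples of words in $\rho$, where $s$ is defined on $\Pi$ and $z$ lists the values on the edges of $K$. Every $t\in W(s)$ defines, by fixed words in $(t,z)$, a homomorphism $L\to\Gamma$ that agrees with $\rho$ on $P_0$. For $t=s\varphi$ it is $\rho\varphi$. Now apply proposition 4.2. $\square$

## §5. Stability

By section 3, Diophantine conditions do not notice the interchange of two terms of an indiscernible sequence. Sections 2 and 4 extend this to the formulas in the following form of quantifier elimination, which we have not used so far.

**Theorem 5.1** ([KM3], sections 2 and 6, based on [KM2] and [Se7]). *Every definable set over $\Gamma$ is a Boolean combination of sets defined by formulas*
$$\exists x\,\big(U(p,x)=1\ \wedge\ \neg\,\exists y\ V(p,x,y)=1\big),$$
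*where $U$ and $V$ are finite systems of equations with coefficients in $\Gamma$.*

A formula $\phi(p,q)$ is *stable* if there is a bound on the length of sequences $(a_i,b_i)$ for which $\phi(a_i,b_j)$ holds exactly when $i<j$. A theory is stable if all its formulas are.

**Theorem 5.2.** *Every non-elementary torsion-free hyperbolic group, and in particular every non-abelian free group $F_k$, has a stable first order theory.*

*Proof:* Boolean combinations of stable formulas are stable. By theorem 5.1 it suffices to treat
$$\phi(p,q):\qquad\exists x\,\big(U(p,q,x)=1\ \wedge\ \neg\,\exists y\ V(p,q,x,y)=1\big).$$
If $\phi$ is unstable, some $\mathcal N$ contains an indiscernible sequence $e_i=(a_i,b_i)$ for which $\phi(a_0,b_1)$ is true and $\phi(a_1,b_0)$ is false. Let $x$ witness $\phi(a_0,b_1)$.

By theorem 3.1, the lifts $\tilde a_0,\tilde b_1,\tilde x$ under some section $\theta$ extend to a solution of $\tilde U$ in $F^*$. Let $L$ be generated by this solution and $F$, and let $P_0=\langle F,\tilde a_0,\tilde b_1\rangle$. Define
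$$D=\{\rho\in Hom(L,\Gamma):\ \exists y\ V(\rho(\tilde a_0),\rho(\tilde b_1),\rho(\tilde x),y)=1\}.$$
By the choice of $x$, we have $\pi\iota_L\notin D^*$. Take $L'\le H_0$, $\Psi$ and $\psi\in\Psi^*$ from theorem 2.2, and $D'$ from theorem 4.1.

The group $L'$ is contained in $\langle u_0,v_1\rangle$, where $u_i$ and $v_i$ are finite tuples that are functions of $e_i$ over $\mathcal M_0$. We include $\theta(a_i)$ and the generators of $F$ in $u_i$, and $\theta(b_i)$ in $v_i$. By corollary 3.3(1) for the group $F$, the assignment $u_0\mapsto u_1$, $v_1\mapsto v_0$ defines a homomorphism $\sigma:L'\to F^*$.

Consider any homomorphism $L\to\Gamma^*$ that agrees with $\pi\sigma$ on $P_0$. By theorem 3.1(1), it sends $\tilde x$ to a solution of $U(a_1,b_0,x)=1$. Since $\phi(a_1,b_0)$ is false, it lies in $D^*$. So theorem 4.1(1) gives $\pi\sigma\in D'^*$.

This is a Diophantine condition on $(\pi u_1,\pi v_0)$. By corollary 3.3(1) it also holds for $(\pi u_0,\pi v_1)$, that is, $\pi\iota_{L'}\in D'^*$. Theorem 4.1(2) now gives $\pi\iota_L=\pi\iota_{L'}\psi\in D^*$, a contradiction. $\square$
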